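# Estimating the marginal survival function under dependent censoring: the optimal number of covariates

Claude

*Autonomous unpublished manuscript*

**Abstract.** Zeng (2004) showed that, for a fixed number of covariates, the marginal survival function has a root-$n$, asymptotically Gaussian estimator whenever one of two Cox working models is correct. We determine how many covariates this double robustness can accommodate. We construct an estimator that has the property uniformly for $p\le c\,n/\log n$ covariates and is efficient when both models are correct. No sparsity or smoothness is assumed, and the covariate distribution is unknown. The order $n/\log n$ is optimal: at a sufficiently large multiple of it, no estimator is root-$n$ consistent, even when both models are correct. The estimator removes bias of all orders by giving the observations complex random weights whose higher moments vanish.

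*Key words and phrases.* Dependent censoring, double robustness, bias correction, high-dimensional covariates, minimax lower bound.

## 1. Introduction

In a study with dropout we observe $n$ independent copies of $O=(Y,R,L)$. Here $Y=T\wedge C$ is the smaller of a failure time and a censoring time, $R=I(T\le C)$, and $L\in\mathbb R^p$ is a vector of baseline covariates. The marginal survival function $S(t)=P(T>t)$ is identified when $T$ and $C$ are independent given $L$. Investigators record many covariates to make this assumption credible, so it matters how large $p$ may be.

Zeng (2004, Theorem 3.2) fitted Cox working models for $T$ and $C$ and smoothed over the two fitted indices. His estimator is asymptotically Gaussian at rate $\sqrt n$ if either model is correct, and efficient if both are. That theorem keeps $p$ fixed. When $p$ grows and only one model is correct, a smooth function of the fitted coefficients typically has bias of order $p/n$, which is not negligible once $p$ reaches $\sqrt n$.

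In this article we obtain the same conclusions for $p\le c_0n/\log n$, uniformly over the union of the two models. We also prove that no estimator can do so for $p\ge c_1n/\log n$. The covariates need only have bounded leverage and a well-conditioned covariance matrix. They may be continuous, categorical or mixed, and need not be sub-Gaussian. The hazard whose model is wrong may be any bounded function.

Doubly robust estimation for censored data goes back to Robins and Rotnitzky (1992). Westling et al. (2024) allow flexible nuisance estimates, with both consistent for root-$n$ inference. Díaz (2019) allows one to be inconsistent, in discrete time and under $n^{-1/4}$-type rate conditions. Methods for high-dimensional working models rely on sparsity; see Tan (2020) and Liu, Wang and Wang (2023) for treatment effects and Xu et al. (2026) for survival data. With dense coefficients and one wrong model, these conditions restrict $p$ to about $\sqrt n$. For nonlinear estimating equations, Lin et al. (2024) reach $p$ of nearly the order $n^{2/3}$ by the jackknife, under tail conditions. Higher-order $U$-statistics come within logarithmic factors of $n$ for linear sieves [Liu et al. (2017)] and for smooth functionals of a mean, such as least squares coefficients [Chang and Kuchibhotla (2026)]. A Cox coefficient is not of either form. Chen, Liu and Mukherjee (2024) treat generalized linear models with $p\asymp n$, for Gaussian covariates or for linear transforms of independent coordinates. To our knowledge, the range $n/\log n$ has not previously been attained for a general unknown design.

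Our main device is a complex weight $w$ with $Ew=1$ and $Ew^k=0$ for $k\ge2$. Averaging a holomorphic statistic over such weights deletes every term in which an observation interacts with itself, and these terms cause the bias. Complex Gaussian noise has been used in a related way to correct for measurement error [Novick and Stefanski (2002)]. We also use the partial likelihood for pairs [Holt and Prentice (1974)] and separate folds for the two nuisance fits [Newey and Robins (2018)]. The lower bound uses moment matching, as in Wu and Yang (2016) and Zeng et al. (2024). The latter paper obtains its bound for treatment effects from rare covariate categories, which our assumptions exclude.

Section 2 constructs the estimator. Section 3 states its properties and the lower bound, and Section 4 discusses what remains open. The longer proofs are in the Appendix.

## 2. Estimation

Scale time so that the study ends at $1$. Write $h_T,h_C$ for the conditional hazards given $L$, and $H_T,H_C$ for their integrals. The working models are

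$$h_T(t|l)=\lambda_T(t)e^{\beta'l},\qquad h_C(t|l)=\lambda_C(t)e^{\gamma'l}.$$

A prime denotes transposition without conjugation. The procedure uses the constant $K$ from the assumptions in Section 3. Put

$$a_0=\tfrac12e^{-K-1},\qquad b_0=2e^{K+1},\qquad \rho=20b_0/a_0,\qquad q=8/\rho^2 .$$

*Step 1.* Let $m=\lfloor n/6\rfloor$, and form three folds, each of $m$ consecutive pairs of observations. For a pair $(O,\tilde O)$, define

$$x^T=\tfrac12(\tilde L-L)\{I(Y<\tilde Y,R=1)-I(\tilde Y<Y,\tilde R=1)\}.$$

Define $x^C$ in the same way with $R=0$ and $\tilde R=0$. We write $x$ for either vector.

*Step 2.* Give each pair an independent weight $w$. With probability $1-q$, set $w=1$. Otherwise set $w=\rho e^{i\omega}$, where $\omega\in[0,2\pi)$ has density

$$\frac1{2\pi}\Big\{1+\frac2\rho\cos\omega-\frac{2(1-q)}q\sum_{k\ge2}\rho^{-k}\cos k\omega\Big\}.$$

This is nonnegative because $2/\rho+\rho/\{4(\rho-1)\}\le1$. Reading off its Fourier coefficients gives

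$$Ew=1,\qquad Ew^k=0\quad(k\ge2),\qquad E|w-1|\le10/\rho=a_0/(2b_0).\tag{2.1}$$

*Step 3.* Let $[z]$ be the point nearest to $z\in\mathbb C$ in the rectangle

$$\Gamma=\{z:|\mathrm{Re}\,z|\le K+1,\ |\mathrm{Im}\,z|\le e^{-2K-2}/4\},$$

and put $\psi(z)=e^{[z]}+z-[z]$. Within a fold, solve

$$\frac1m\sum_{i=1}^m w_ix_i\psi(\theta'x_i)=0,\qquad\theta\in\mathbb C^p.\tag{2.2}$$

We show in the Appendix that there is exactly one root $\hat\theta$ if

$$W=m^{-1}\sum_i(a_0-b_0|w_i-1|)x_ix_i'$$

is positive definite. The equation is then strongly monotone, and a linearly convergent fixed-point iteration solves it. If $W$ is not positive definite, set $\hat\theta=0$. Using $x^T$ gives $\hat\beta$, and using $x^C$ gives $\hat\gamma$. Write $\eta_\theta(l)=[\theta'l]$.

*Step 4.* For functions $\eta,\zeta$ of $l$ and a measure $Q$ on observations, form the Breslow cumulative hazards

$$A(t|l)=e^{\eta(l)}\int_0^t\frac{Q(Y\in du,R=1)}{Q\{I(Y\ge u)e^{\eta(L)}\}},\qquad B(t|l)=e^{\zeta(l)}\int_0^t\frac{Q(Y\in du,R=0,Y<1)}{Q\{I(Y\ge u)e^{\zeta(L)}\}}.$$

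Let $F_t(\eta,\zeta,Q)=\int\phi_t(O;A,B)\,dQ$, where

$$\phi_t(O;A,B)=e^{-A(t|L)}\Big\{1-RI(Y\le t)e^{(A+B)(Y|L)}+\int_0^{t\wedge Y}e^{(A+B)(u|L)}\,dA(u|L)\Big\}.$$

This is the usual augmented inverse-weighted summand.

*Step 5.* Compute $\hat\beta$ from one fold and $\hat\gamma$ from the next, and let $Q$ be the empirical measure of the $2m$ observations in the third. Evaluate $\mathrm{Re}\,F_t(\eta_{\hat\beta},\eta_{\hat\gamma},Q)$, replacing it by $0$ if $Q(Y=1)<e^{-2K}/2$. Average over the three cyclic assignments of the folds and over $n$ independent draws of the weights. This defines $\hat S_n(t)$ at $t_j=j/J$, $0\le j\le J=\lceil n^{2/3}\rceil$. Interpolate linearly between these points.

## 3. Main results

Fix $K\ge12$. We impose the following conditions.

**Assumption 3.1.** $T$ and $C$ are independent given $L$, and $C\le1$.

**Assumption 3.2.** The hazards $h_T$ on $[0,1]$ and $h_C$ on $[0,1)$ exist and are at most $K$. Also, $P(R=1)\ge1/K$ and $P(R=0,Y<1)\ge1/K$.

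**Assumption 3.3.** $\|L\|^2\le Kp$ and $K^{-1}I\preceq\mathrm{Cov}(L)\preceq E(LL')\preceq KI$.

Let $\mathcal M_T$ consist of the laws that satisfy these assumptions and the working model for $T$, with $|\beta'L|\le K$. Define $\mathcal M_C$ similarly, with $|\gamma'L|\le K$.

**Remark 3.1.** Bounded hazards replace the twice differentiable densities of Zeng (2004), and $L$ need not have a density. Nothing is assumed about the limiting coefficient of a wrong model. For fixed $p$, Assumption 3.3 holds for some $K$ whenever $L$ is bounded and not collinear, and the bounds on the linear predictors are then automatic.

Constants implied by $\lesssim$ and $O(\cdot)$ depend only on $K$, as does the small positive constant $c$, which may change between occurrences. We take $n$ large and write $\|\cdot\|_1,\|\cdot\|_2$ for the $L^1(P)$ and $L^2(P)$ norms. In Sections 3.1 and 3.2 we assume

$$p\le c_0\,n/\log n,\tag{3.1}$$

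where $c_0=c_0(K)>0$ is sufficiently small.

### 3.1. Asymptotic properties of $\hat\beta$ and $\hat\gamma$

**Lemma 3.1.** *Under Assumptions 3.1–3.3, $\|x\|^2\le Kp$ and $cI\preceq E(xx')\preceq(K/2)I$. In $\mathcal M_T$, the vector $x=x^T$ satisfies $|\beta'x|\le K$ and $E(xe^{\beta'x}\mid L,\tilde L)=0$. The analogous statements hold for $x^C$ and $\gamma$ in $\mathcal M_C$.*

*Proof.* We treat $x^T$. Put $D=(\tilde L-L)/2$. The upper bounds follow from $x\in\{D,-D,0\}$. Since $P(\tilde Y=1\mid\tilde L)\ge e^{-2K}$,

$$E(xx')\succeq e^{-2K}E(R\,DD')\succeq\tfrac14e^{-2K}P(R=1)\,\mathrm{Cov}(L).$$

In $\mathcal M_T$, given $(L,\tilde L)$, the first member leaves first and by failure with probability $\alpha e^{\beta'L}$. The second does so with probability $\alpha e^{\beta'\tilde L}$. Here

$$\alpha=\int_0^1\lambda_T(u)P(Y\ge u\mid L)P(\tilde Y\ge u\mid\tilde L)\,du .$$

The conditional mean is therefore $\alpha D(e^{\beta'L+\beta'D}-e^{\beta'\tilde L-\beta'D})=0$. ∎

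Let $\mathcal D$ be the set of measurable functions from the support of $L$ into $\Gamma$. Let $\mathcal D^+$ be its open $1/2$-neighborhood in the supremum norm. Call $\Phi:\mathcal D^+\to\mathbb C$ *regular* if it is holomorphic and $|\Phi(\eta)-\Phi(\tilde\eta)|\le\|\eta-\tilde\eta\|_1$.

**Theorem 3.1.** *Suppose that Assumptions 3.1–3.3 and (3.1) hold.*

(i) *The equation $E\{x\psi(\theta'x)\}=0$ has a unique solution $\theta^*\in\mathbb R^p$, and $E\min(1,\|\hat\theta-\theta^*\|^2)\lesssim p/n$.*

(ii) *If the law belongs to the corresponding model $\mathcal M_T$ or $\mathcal M_C$, then $\theta^*$ is the true coefficient, and every regular $\Phi$ satisfies*

$$E\Big|\Phi(\eta_{\hat\theta})-\Phi(\eta_{\theta^*})+\frac1m\sum_{i=1}^mw_i\,g'\Sigma^{-1}x_ie^{\theta^{*\prime}x_i}\Big|^2\lesssim\frac p{n^2}.\tag{3.2}$$

*Here $\Sigma=E(xx'e^{\theta^{*\prime}x})$, and $g$ is the gradient of $\theta\mapsto\Phi(\eta_\theta)$ at $\theta^*$.*

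A bias of order $p/n$ would contribute $p^2/n^2$ to (3.2). The weights reduce this to $p/n^2=o(1/n)$.

### 3.2. Asymptotic properties of $\hat S_n(t)$

Denote the two solutions in Theorem 3.1(i) by $\beta^*$ and $\gamma^*$. Put $\eta^*=\eta_{\beta^*}$, $\zeta^*=\eta_{\gamma^*}$ and

$$\varphi_t(o)=\frac d{dz}F_t\big(\eta^*,\zeta^*,P+z(\delta_o-P)\big)\Big|_{z=0}.$$

For $P\in\mathcal M_T$, let $g_t$ be the gradient of $\theta\mapsto F_t(\eta_\theta,\zeta^*,P)$ at $\beta$. Let $\chi_t=g_t'\Sigma^{-1}xe^{\beta'x}$, with $x=x^T$. For $P\in\mathcal M_C\setminus\mathcal M_T$, exchange the roles of the two models. Finally, set

$$\Psi_t(O,\tilde O)=\varphi_t(O)+\varphi_t(\tilde O)-2\chi_t,\qquad Z_n(t)=n^{-1/2}\sum_{k=1}^{3m}\Psi_t(O_{2k-1},O_{2k}).$$

**Theorem 3.2.** *Uniformly over $p$ satisfying (3.1) and over $P\in\mathcal M_T\cup\mathcal M_C$,*

$$E\sup_{0\le t\le1}\big|\sqrt n\{\hat S_n(t)-S(t)\}-Z_n(t)\big|\to0,\qquad E\sup_{0\le t\le1}|\hat S_n(t)-S(t)|\lesssim n^{-1/2}.$$

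*Let $G_P$ be the centered continuous Gaussian process with covariance $\frac12E(\Psi_s\Psi_t)$. The bounded Lipschitz distance between the laws of $\sqrt n(\hat S_n-S)$ and $G_P$ in $C[0,1]$ tends to zero, with the same uniformity.*

For a fixed law, this gives $\sqrt n(\hat S_n-S)\Rightarrow G_P$, the conclusion of Zeng's theorem.

**Corollary 3.1.** *If $P\in\mathcal M_T\cap\mathcal M_C$, then $\chi_t=0$ and $\varphi_t=\phi_t(\cdot\,;H_T,H_C)-S(t)$. Thus $\hat S_n$ attains the efficiency bound of the full model throughout the range (3.1).*

The function displayed here is the efficient influence function of the full model; see Zeng (2004, Section 3.2).

**Remark 3.2.** Confidence intervals need no variance formula. As in Ibragimov and Müller (2010), split the sample into a fixed number $k\ge2$ of equal groups, each satisfying (3.1), and compute the estimator in each. Suppose that $\mathrm{Var}\,G_P(t)$ is bounded away from zero. By Theorem 3.2, the Student interval with $k-1$ degrees of freedom then has asymptotically exact coverage when either model is correct.

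### 3.3. Optimality of the number of covariates

**Theorem 3.3.** *Let $0<\delta\le1/4$ and $c_1=(6/\delta)e^{6/\delta}$. If $p\ge c_1n/\log n$, then*

$$\liminf_{n\to\infty}\ \inf_{\tilde S}\ \sup_{P\in\mathcal M_T\cap\mathcal M_C}P\{|\tilde S-S(1)|\ge n^{-\delta}\}\ge\tfrac12,$$

*where the infimum is over all estimators, including randomized ones.*

Hence root-$n$ estimation is possible below one constant multiple of $n/\log n$ and impossible above another. If $p\log n/n\to\infty$, no polynomial rate is attainable.

## 4. Discussion

Theorems 3.2 and 3.3 identify the order of the largest admissible dimension. They also show that, in this order, allowing one working model to be wrong costs nothing. The constants $c_0$ and $c_1$ do not match. The lower bound is a worst case over designs, and special families such as Gaussian covariates may permit larger $p$.

The estimator requires the bound $K$, and its tuning constants were chosen to keep the proofs short. We make no claim about its performance in small samples. Time-dependent covariates, raised by Zeng (2004), are not covered.

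## Appendix: Proofs

Put $\kappa^2=p/m$, so that $\kappa^2\log m\lesssim c_0$. We use two inequalities.

Let $X_i$ be independent centered $p\times p$ complex matrices with $\|X_i\|\le u_1$, and suppose that $\sum EX_iX_i^*$ and $\sum EX_i^*X_i$ have norm at most $u_2$. Bernstein's inequality [Tropp (2012), Theorem 1.6] states that

$$P\Big(\Big\|\sum X_i\Big\|\ge u\Big)\le2p\exp\{-u^2/(2u_2+2u_1u/3)\}.$$

Freedman's (1975) inequality gives the same bound, with $p=1$, for the maximal absolute value of a real martingale started at zero. There $u_1$ bounds the increments and $u_2$ bounds the sum of their conditional variances.

In each application, $u_1,u_2\lesssim\kappa^2$ and $u$ depends only on $K$. We choose $c_0$ so that all these bounds are at most $m^{-30}$.

### Proof of Theorem 3.1(i)

View $\psi$ as a piecewise smooth map of $\mathbb R^2$. Its partial derivatives lie in $\{e^{[z]},1\}$ and $\{ie^{[z]},i\}$, respectively. Moreover, $|e^{[z]}-e^{\mathrm{Re}[z]}|\le e^{-K-1}/4$. So its Jacobian is within $a_0$ of a diagonal matrix with entries in $[e^{-K-1},e^{K+1}]$. It follows that $\psi$ is $b_0$-Lipschitz and

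$$\mathrm{Re}\big[\{\psi(z)-\psi(\tilde z)\}\overline{(z-\tilde z)}\big]\ge a_0|z-\tilde z|^2 .$$

Writing $M(\theta)$ for the left side of (2.2), we obtain

$$\mathrm{Re}\,(\theta-\tilde\theta)^*\{M(\theta)-M(\tilde\theta)\}\ge(\theta-\tilde\theta)^*W(\theta-\tilde\theta).$$

If $W$ is positive definite, $\theta\mapsto\theta-sM(\theta)$ is a contraction for small $s>0$. This proves the assertion in Step 3.

By (2.1), $EW\succeq(a_0/2)E(xx')$. Lemma 3.1 and Bernstein's inequality give $W\succeq cI$ with probability at least $1-m^{-30}$.

The population map is likewise strongly monotone on $\mathbb R^p$. It has a unique zero $\theta^*$, with $\|\theta^*\|\lesssim\|Ex\|\lesssim1$. When $W\succeq cI$, we have $\|\hat\theta-\theta^*\|\lesssim\|M(\theta^*)\|$. Finally,

$$E\|M(\theta^*)\|^2\lesssim\kappa^2E\psi(\theta^{*\prime}x)^2\lesssim\kappa^2 .\qquad∎$$

### Proof of Theorem 3.1(ii)

Write $\beta$ for the true coefficient. Lemma 3.1 shows that $\theta^*=\beta$. We replace the population by the weighted sample one pair at a time, and show that the root moves almost as a martingale.

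**Reduction to finite support.** Draw $m^{12}$ independent copies of $(L,\tilde L)$. Let $\Pi$ be the law of $x$ when the covariate pair is chosen uniformly from these copies and the outcomes follow their true conditional law. Then $\Pi$ has at most $2m^{12}+1$ support points, and $\int xe^{\beta'x}d\Pi=0$ exactly.

After averaging over the copies, a sample of size $m$ from $\Pi$ is within total variation $m^{-10}$ of a true sample. Indeed, this bounds the probability of choosing some copy twice. By Chebyshev's inequality in the Frobenius norm, $\int xx'd\Pi$ and $\int xx'e^{\beta'x}d\Pi$ are within $m^{-2}$ of their true values, except with probability $O(m^{-6})$.

The expression inside the modulus in (3.2) is always $O(\sqrt p)$. It therefore suffices to prove (3.2) for $x_i$ drawn from a fixed such $\Pi$, with $\Sigma$ computed under $\Pi$. The law of $L$ in the definition of regularity is unchanged.

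**Construction of the path.** For a complex measure $\mu$ on the support of $\Pi$, put

$$U(\theta,\mu)=\int xe^{\theta'x}d\mu,\qquad V(\theta,\mu)=\int xx'e^{\theta'x}d\mu .$$

Let

$$\mu_k=\frac1m\sum_{i\le k}w_i\delta_{x_i}+\Big(1-\frac km\Big)\Pi .$$

Call $(\theta,\mu)$ *$\epsilon$-good* if

$$\max_{x\in\operatorname{supp}\Pi}|(\theta-\beta)'x|\le\epsilon,\qquad\|V(\beta,\mu)-\Sigma\|\le\epsilon,\qquad\Big\|\int xx'd|\mu|\Big\|\le3\rho K+\epsilon .$$

For a $2\epsilon$-good pair with $\epsilon\le1$, the Cauchy–Schwarz inequality gives, for every function $f$,

$$\Big\|\int xf\,d\mu\Big\|^2\lesssim\int|f|^2d|\mu|,\qquad\|V(\theta,\mu)-\Sigma\|\lesssim\epsilon,\qquad\|U(\theta,\Pi)\|\lesssim\|\theta-\beta\|\lesssim1.\tag{A.1}$$

Fix $\epsilon=\epsilon(K)\le e^{-2K-2}/8$ so small that every such pair has $\|I-\Sigma^{-1}V(\theta,\mu)\|\le1/2$. In particular, $\|V(\theta,\mu)^{-1}\|\lesssim1$.

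Set $\theta_0=\beta$. Suppose that $(\theta_{k-1},\mu_{k-1})$ is $\epsilon$-good and $U(\theta_{k-1},\mu_{k-1})=0$. Let $\mathcal B_k$ be the ball of radius $\epsilon/\sqrt{Kp}$ about $\theta_{k-1}$. For a support point $x$ and complex $y,z$, consider

$$\nu=\mu_{k-1}+y\Pi+z\delta_x,\qquad|y|\le c/\sqrt p,\quad|z|\le c/p .$$

The pair $(\theta,\nu)$ is $2\epsilon$-good for every $\theta\in\mathcal B_k$. The map $\theta\mapsto\theta-\Sigma^{-1}U(\theta,\nu)$ is $1/2$-Lipschitz on $\mathcal B_k$ and moves its center by $O(|y|+\sqrt p|z|)$. For small $c$, it therefore has a unique fixed point $\theta(y,z)$ in the interior of $\mathcal B_k$. As a uniform limit of iterates, this point is holomorphic in $(y,z)$, and

$$\|\theta(y,z)-\theta_{k-1}\|\lesssim|y|+\sqrt p\,|z|.\tag{A.2}$$

Take $x=x_k$ and put $\theta_k=\theta(-1/m,w_k/m)$. This is permitted because $p/m\to0$, and it gives $U(\theta_k,\mu_k)=0$.

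Let $\sigma$ be the first $k\le m$ at which $(\theta_k,\mu_k)$ is not $\epsilon$-good, with $\sigma=\infty$ if there is none. Keep $\theta_k$ constant after $\sigma$. The increments $\Delta_k=\theta_k-\theta_{k-1}$ satisfy $\|\Delta_k\|\lesssim\sqrt p/m$. Write $E_k$ for expectation given $(x_i,w_i)_{i\le k}$, and put $V_k=V(\theta_k,\mu_k)$. The next two calculations are on the event $k\le\sigma$.

**Conditional mean.** Let $f$ be determined by the past, and holomorphic and $O(1)$-Lipschitz on $\mathcal B_k$. We claim that

$$|E_{k-1}f(\theta_k)-f(\theta_{k-1})|\lesssim\sqrt p/m^2.\tag{A.3}$$

Put $G(y)=f(\theta(y,0))$, which does not depend on $x$. Expanding in powers of $z$ and using (2.1), we find that the mean of $f(\theta_k)$ over $w_k$ is exactly

$$G(-1/m)+m^{-1}\partial_zf(\theta(-1/m,z))\big|_{z=0}.$$

Implicit differentiation at $z=0$ gives $\partial_z\theta=-V^{-1}xe^{\theta'x}$ and $\partial_y\theta=-V^{-1}U(\theta,\Pi)$, where $V=V(\theta(y,0),\mu_{k-1}+y\Pi)$. Hence $\int\partial_z\theta\,d\Pi(x)=\partial_y\theta$, and

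$$E_{k-1}f(\theta_k)=G(-1/m)+m^{-1}\frac{dG}{dy}(-1/m).$$

By (A.2), $|G(y)-G(0)|\lesssim p^{-1/2}$ for $|y|\le c/\sqrt p$. Cauchy's estimate bounds the second derivative of $G$ by $O(\sqrt p)$ for $|y|\le1/m$. Taylor's formula now proves (A.3).

**Conditional variance.** Expanding $U(\theta_k,\mu_k)=0$ gives

$$V_{k-1}\Delta_k=-m^{-1}w_kx_ke^{\theta_{k-1}'x_k}+e_k,\tag{A.4}$$

where

$$e_k=-\int xe^{\theta_{k-1}'x}(e^{\Delta_k'x}-1-\Delta_k'x)\,d\mu_{k-1}-\frac{w_k}mx_ke^{\theta_{k-1}'x_k}(e^{\Delta_k'x_k}-1)+\frac1mU(\theta_k,\Pi).$$

Since $|\Delta_k'x|\lesssim\kappa^2$, every $v\in\mathbb C^p$ satisfies

$$|v'e_k|\lesssim\int|v'x|\,|\Delta_k'x|^2d|\mu_{k-1}|+\frac{\kappa^2}m|v'x_k|+\frac{\|v\|}m(\|\theta_{k-1}-\beta\|+\kappa^2).$$

Let $s^2=\sup_{\|u\|=1}E_{k-1}|u'\Delta_k|^2$, which is finite. The square of the last integral is at most

$$\int|v'x|^2|\Delta_k'x|^2d|\mu_{k-1}|\cdot\int|\Delta_k'x|^2d|\mu_{k-1}| .$$

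The second factor is $O(p/m^2)$. If $v$ is determined by the past, the first has conditional mean $O(\|v\|^2ps^2)$. Thus

$$E_{k-1}|v'e_k|^2\lesssim\|v\|^2\{\kappa^4s^2+m^{-2}(\kappa^4+\|\theta_{k-1}-\beta\|^2)\}.$$

Taking $v=V_{k-1}^{-1}u$ in (A.4) yields $s^2\lesssim m^{-2}+\kappa^4s^2$. Since $\kappa\to0$, we conclude that

$$s^2\lesssim m^{-2},\qquad E_{k-1}|v'e_k|^2\lesssim\|v\|^2m^{-2}(\kappa^4+\|\theta_{k-1}-\beta\|^2).\tag{A.5}$$

**The path is not stopped.** Fix $l$ with $\|l\|^2\le Kp$. By (A.3) and (A.5), $l'(\theta_k-\beta)$ is a martingale plus a drift of total size $O(\kappa^2)$. The martingale increments and the sum of their conditional variances are both $O(\kappa^2)$. Freedman's inequality, applied to the real and imaginary parts, gives

$$P\Big(\max_k|l'(\theta_k-\beta)|>\epsilon\Big)\lesssim m^{-30}.\tag{A.6}$$

A union bound over the support of $\Pi$ controls the first condition for goodness. Bernstein's inequality controls the other two, because

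$$V(\beta,\mu_k)-\Sigma=\frac1m\sum_{i\le k}(w_ix_ix_i'e^{\beta'x_i}-\Sigma),\qquad|\mu_k|\le\Pi+\frac\rho m\sum_{i\le m}\delta_{x_i}.\tag{A.7}$$

Hence $P(\sigma\le m)\lesssim m^{-18}$. If $\sigma>m$, all $\theta_m'x_i$ lie in $\Gamma$, so $\theta_m$ solves (2.2). The bound on $W$ from part (i) also holds under $\Pi$. Therefore

$$P(\sigma>m,\ \hat\theta=\theta_m)\ge1-O(m^{-18}).\tag{A.8}$$

**Second moments.** Let $j\le k$, and let $u$ be determined at time $j$. By (A.3) and (A.5),

$$E_j|u'(\theta_k-\theta_j)|^2\lesssim\|u\|^2/m .$$

It follows that, for all $i$ and $k$,

$$E\|\theta_k-\beta\|^2\lesssim\kappa^2,\qquad E\{|(\theta_k-\beta)'x_i|^2\mid x_i\}\lesssim\kappa^2.\tag{A.9}$$

For $i>k$, the second bound follows from independence. For $i\le k$, write $\theta_k-\beta=(\theta_{i-1}-\beta)+\Delta_i+(\theta_k-\theta_i)$. The first term is independent of $x_i$, the second has $|\Delta_i'x_i|\lesssim\kappa^2$, and the third is bounded by conditioning at time $i$.

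For fixed $v$ and $k<\sigma$, (A.1) gives

$$\|(V_k-\Sigma)v\|^2\lesssim\|\{V(\beta,\mu_k)-\Sigma\}v\|^2+\int|v'x|^2|(\theta_k-\beta)'x|^2d|\mu_k| .$$

Taking expectations and using (A.7) and (A.9), we obtain

$$E\{\|(V_k-\Sigma)v\|^2I(k<\sigma)\}\lesssim\kappa^2\|v\|^2.\tag{A.10}$$

**Expansion of $\Phi$.** At $\eta\in\mathcal D$, regularity and Cauchy's estimate give

$$|D\Phi[f]|\le\|f\|_1,\qquad|D^2\Phi[f,\tilde f]|\lesssim\|f\|_1\|\tilde f\|_\infty .$$

These imply $|D^2\Phi[f,\tilde f]|\lesssim\|f\|_2\|\tilde f\|_2$. Indeed, for a finite partition $(B_i)$, the symmetric array $b_{ij}=D^2\Phi[I_{B_i},I_{B_j}]$ has $\sum_j|b_{ij}|\lesssim P(L\in B_i)$. The inequality $2|uv|\le|u|^2+|v|^2$ proves the claim for simple functions, which are uniformly dense.

Let $N_k=\{l:|(\theta_{k-1}-\beta)'l|>\epsilon\}$, and let $\pi_k$ be its measure under the law of $L$. By (A.6) and Fubini's theorem, $E\pi_k\lesssim m^{-30}$. For $\theta\in\mathcal B_k$, let $f_k(\theta)$ be the value of $\Phi$ at the function equal to $\beta'l$ on $N_k$ and to $\theta'l$ elsewhere. This function belongs to $\mathcal D$. So $f_k$ is holomorphic with bounded gradient and Hessian, and

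$$|f_k(\theta)-\Phi(\eta_\theta)|\lesssim\pi_k,\qquad\|\nabla f_k(\theta_{k-1})-g\|\lesssim\|\theta_{k-1}-\beta\|+\pi_k^{1/2}.$$

Put $v=\Sigma^{-1}g$ and $v_k=V_{k-1}^{-1}\nabla f_k(\theta_{k-1})$. Since

$$v_k-v=V_{k-1}^{-1}\{\nabla f_k(\theta_{k-1})-g+(\Sigma-V_{k-1})v\},$$

(A.9) and (A.10) give $E\{\|v_k-v\|^2I(k\le\sigma)\}\lesssim\kappa^2$. Define

$$d_k=I(k\le\sigma)\{f_k(\theta_k)-f_k(\theta_{k-1})+m^{-1}w_kv'x_ke^{\beta'x_k}\}.$$

By (A.3), $|E_{k-1}d_k|\lesssim\sqrt p/m^2$. By (A.4), on $k\le\sigma$,

$$d_k=-\frac{w_k}m\Big\{(v_k-v)'x_ke^{\theta_{k-1}'x_k}+v'x_k(e^{\theta_{k-1}'x_k}-e^{\beta'x_k})\Big\}+v_k'e_k+O(\|\Delta_k\|^2).$$

Now (A.5) and (A.9) give $E|d_k|^2\lesssim\kappa^2/m^2$. Orthogonality of martingale differences yields

$$E\Big|\sum_kd_k\Big|^2\lesssim\frac{\kappa^2}m+\frac p{m^2}\lesssim\frac p{m^2}.$$

On the event in (A.8), the expression in (3.2) equals $\sum_kd_k+O(\sum_k\pi_k)$. Off that event it is $O(\sqrt p)$. This proves (3.2). ∎

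### Proof of Theorem 3.2

Let $\mathcal Q$ be the set of probability measures on observations with $Q(Y=1)\ge e^{-2K}/4$. Let $\mathcal Q^+$ be the set of complex measures within a sufficiently small total variation distance $c$ of $\mathcal Q$.

**Lemma A.1.** *On $\mathcal D^+\times\mathcal D^+\times\mathcal Q^+$, the function $F_t$ is bounded and holomorphic. For $s<t$,*

$$|F_t(\eta,\zeta,Q)-F_t(\tilde\eta,\tilde\zeta,Q)|\lesssim\int(|\eta-\tilde\eta|+|\zeta-\tilde\zeta|)\,d|Q|,\qquad|F_t-F_s|\lesssim|Q|(s<Y\le t,R=1).$$

*At $Q=P$, the quotient $(F_t-F_s)/(t-s)$ is $O(1)$-Lipschitz in $(\eta,\zeta)$ for $\|\cdot\|_1$. Moreover, $F_t(\eta^*,\zeta,P)=S(t)$ for all $\zeta$ if $P\in\mathcal M_T$, and $F_t(\eta,\zeta^*,P)=S(t)$ for all $\eta$ if $P\in\mathcal M_C$.*

*Proof.* On $\mathcal D^+$ we have $\mathrm{Re}\,e^\eta\ge c$, so the denominators in Step 4 are bounded away from zero. Hence $A(\cdot|l)$ has bounded total variation and depends holomorphically on $(\eta,Q)$. Replacing $\eta$ by $\tilde\eta$ changes it, in total variation, by $O(|\eta-\tilde\eta|(l)+\int|\eta-\tilde\eta|\,d|Q|)$. Its variation on $(s,t]$ is $O(|Q|(s<Y\le t,R=1))$. The function $B$ has the corresponding properties. The first assertions follow from the formula for $\phi_t$.

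At $Q=P$, the function $A$ has the bounded time derivative

$$\dot A(u|l)=e^{\eta(l)}\,\frac{E\{h_Te^{-H_T-H_C}(u|L)\}}{E\{e^{\eta(L)}e^{-H_T-H_C}(u|L)\}},$$

which obeys the same Lipschitz bound. Conditioning on $L$ gives

$$P\phi_t(\cdot\,;A,B)=E\Big[e^{-A(t)}\Big\{1-\int_0^te^{A+B-H_T-H_C}\,d(H_T-A)\Big\}\Big].\tag{A.11}$$

Since $e^{-H_T(t)}=e^{-A(t)}\{1-\int_0^te^{A-H_T}(h_T-\dot A)\,du\}$, it follows that

$$F_t-S(t)=E\Big[e^{-A(t)}\int_0^te^{A-H_T}(1-e^{B-H_C})(h_T-\dot A)\,du\Big].$$

The almost everywhere derivative of this expression in $t$ is $O(1)$-Lipschitz in $(\eta,\zeta)$, which proves the claim about quotients. In $\mathcal M_T$, the choice $\eta=\eta^*$ gives $A=H_T$. In $\mathcal M_C$, the choice $\zeta=\zeta^*$ gives $B=H_C$. In either case the expression vanishes. ∎

By symmetry, suppose that $P\in\mathcal M_T$. Fix one assignment of the folds and one draw of the weights. Write $\hat\eta=\eta_{\hat\beta}$ and $\hat\zeta=\eta_{\hat\gamma}$. These functions and the third fold are mutually independent. Theorem 3.1(i) gives

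$$E(\|\hat\eta-\eta^*\|_2^2+\|\hat\zeta-\zeta^*\|_2^2)\lesssim\kappa^2.\tag{A.12}$$

**The third fold.** Condition on $(\hat\eta,\hat\zeta)$, and let $\hat\varphi_t$ be defined as $\varphi_t$ with these arguments. Derivatives of $F_t$ in $Q$ are integrals against bounded kernels, as direct differentiation shows. In particular, $P\hat\varphi_t=0$.

Put $N=2m$ and $Q_k=N^{-1}\sum_{i\le k}\delta_{O_i}+(1-k/N)P$. Let $\tau$ be the first $k$ with $Q_k(Y=1)<e^{-2K}/2$. Hoeffding's inequality gives $P(\tau\le N)\le Ne^{-cN}$.

Let $G$ be either $F_t$ or $Q\mapsto DF_t(Q)[\delta_o-P]$, with $o$ fixed. Cauchy's estimates give, for $k\le\tau$,

$$G(Q_k)-G(Q_{k-1})=N^{-1}DG(Q_{k-1})[\delta_{O_k}-P]+O(N^{-2}).$$

The leading term is a martingale difference of size $O(1/N)$. Hence $E|G(Q_{k\wedge\tau})-G(P)|^2\lesssim1/N$. With the second choice of $G$, this shows that

$$E\big\{|DF_t(Q_{k-1})[\delta_{O_k}-P]-\hat\varphi_t(O_k)|^2I(k\le\tau)\big\}\lesssim1/N .$$

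Summing the expansion for $G=F_t$, we get

$$E\big\{|F_t(Q_N)-F_t(P)-Q_N\hat\varphi_t|^2I(\tau>N)\big\}\lesssim N^{-2}.$$

The expected maximum of this remainder over the grid is therefore $O(\sqrt J/n)=o(n^{-1/2})$. The event $\tau\le N$, which includes the exceptional case in Step 5, is negligible by boundedness.

Next apply Cauchy's estimate in $z$ to the bounds of Lemma A.1 at $P+z(\delta_o-P)$. Both $\varphi_t$ and $\hat\varphi_t$ are bounded and have increments $O(t-s+RI(s<Y\le t))$. Also,

$$\sup_t\|\hat\varphi_t-\varphi_t\|_2\lesssim\|\hat\eta-\eta^*\|_2+\|\hat\zeta-\zeta^*\|_2 .$$

By partitioning $[0,1]$, we see that these classes, and their differences, have $L^2(P)$ bracketing numbers polynomial in the inverse bracket size.

For a bounded class with such bracketing numbers and with $L^2(P)$ norms at most $\delta\lesssim1$, Lemma 3.4.2 of van der Vaart and Wellner (1996) implies

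$$E\sup_f|\sqrt N(Q_N-P)f|\lesssim(\delta+N^{-1/4})^{1/2}.\tag{A.13}$$

By (A.12), we may therefore replace $\hat\varphi_t$ by $\varphi_t$. Thus, uniformly over the grid,

$$F_t(\hat\eta,\hat\zeta,Q_N)=F_t(\hat\eta,\hat\zeta,P)+Q_N\varphi_t+o(n^{-1/2}).\tag{A.14}$$

Here and below, the remainder is measured by its expected maximum.

**The fitted coefficients.** Condition on $\hat\zeta$, and put

$$\Phi_j=J(F_{t_j}-F_{t_{j-1}})(\cdot,\hat\zeta,P).$$

By Lemma A.1, $\Phi_j$ is a bounded multiple of a regular functional, and $\Phi_j(\eta^*)=J\{S(t_j)-S(t_{j-1})\}$. Theorem 3.1(ii) applies to it with an $L^2$ remainder $O(\kappa/\sqrt m)$.

Let $\Phi_j^*$ be the same functional with $\zeta^*$ in place of $\hat\zeta$, and let $\Lambda=D(\Phi_j-\Phi_j^*)(\eta^*)$. Lemma A.1 and Cauchy's estimate give

$$|\Lambda f|\lesssim\|f\|_1,\qquad|\Lambda f|\lesssim\|\hat\zeta-\zeta^*\|_1\|f\|_\infty .$$

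Splitting $f$ at a level $u$ gives $|\Lambda f|\lesssim u\|\hat\zeta-\zeta^*\|_1+\|f\|_2^2/u$. Optimizing in $u$ gives $|\Lambda f|\lesssim\|\hat\zeta-\zeta^*\|_1^{1/2}\|f\|_2$.

By (A.12), replacing the gradient of $\Phi_j$ by that of $\Phi_j^*$ changes the linear term in (3.2) by $O(\sqrt{\kappa/m})$ in $L^2$. Divide these expansions by $J$ and sum them, using $F_0=S(0)=1$. We obtain

$$E\max_j\Big|F_{t_j}(\hat\eta,\hat\zeta,P)-S(t_j)+\frac1m\sum_iw_i\chi_{t_j}(x_i)\Big|\lesssim\sqrt{\kappa/m}=o(n^{-1/2}).\tag{A.15}$$

Lemma A.1 also shows that $g_0=0$ and $\|g_t-g_s\|\lesssim|t-s|$.

Now take real parts in (A.14) and (A.15), and average as in Step 5. The averaged weights are independent, with mean $1$ and variance $O(1/n)$. Replacing them by $1$ costs $O(\sqrt{p/(mn)})=o(n^{-1/2})$, uniformly in $t$. This proves the first assertion of the theorem on the grid.

**The Gaussian limit.** By (A.13), the $\varphi$ part of $Z_n$ has bounded expected supremum and is asymptotically equicontinuous in mean, uniformly in $P$.

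The $\chi$ part equals $g_t'\xi_n$, where $\xi_n$ is centered with covariance matrix of norm $O(1)$. Its increments are at most

$$|t-s|^{1/2}\Big(\int_0^1|\dot g_u'\xi_n|^2du\Big)^{1/2},$$

and the integral has bounded mean. So this part has the same two properties. Since $S$ is Lipschitz and $\sqrt n/J\to0$, the expansion extends from the grid to $[0,1]$. The bound on the expected supremum follows.

Finally, take any sequence of admissible dimensions and laws. We have $\Psi_0=0$ and $E(\Psi_t-\Psi_s)^2\lesssim|t-s|$. Every subsequence therefore has a further subsequence along which the covariance functions converge uniformly. Since $|\Psi_t|\lesssim\sqrt p=o(\sqrt n)$, Lindeberg's theorem gives convergence of the finite-dimensional distributions of $Z_n$.

The increment bound makes the processes $G_P$ tight in $C[0,1]$. Hence $\sqrt n(\hat S_n-S)$ and $G_P$ have the same weak limit along the subsequence. This proves the uniform Gaussian approximation. ∎

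### Proof of Corollary 3.1

When both models hold, $F_t(\cdot,\zeta^*,P)$ is constant by Lemma A.1, so $g_t=0$.

At $Q=P+z(\delta_o-P)$, the differences $A-H_T$ and $B-H_C$ have total variation $O(|z|)$. Formula (A.11) remains valid when $A$ and $B$ have jumps. With $D=A-H_T$, it gives

$$P\phi_t(\cdot\,;A,B)=E\big[e^{-H_T(t)}e^{-D(t)}\{1+D(t)\}\big]+O(|z|^2)=S(t)+O(|z|^2).$$

Thus $F_t=S(t)+z\{\phi_t(o;H_T,H_C)-S(t)\}+O(|z|^2)$. ∎

### Proof of Theorem 3.3

**A submodel.** Put $d=p+1$. Let $l_1,\ldots,l_d\in\mathbb R^p$ be the vertices of a regular simplex, with

$$\sum_jl_j=0,\qquad d^{-1}\sum_jl_jl_j'=I,\qquad\|l_j\|^2=p .$$

Given $u_j\in[1,2]$ and $a_j,b_j\in\{1,2\}$, set

$$P(L=l_j)=\frac{u_j}{\sum_iu_i},\qquad h_C(t|l_j)=2b_jI(t<\tfrac12),\qquad h_T(t|l_j)=2a_jI(t\ge\tfrac12).$$

Every function on the vertices is affine. So both Cox models hold, with linear predictors bounded by $\log2$. Also, $I/2\preceq\mathrm{Cov}(L)\preceq E(LL')\preceq2I$, and both kinds of exit have probability at least $1/12$. These laws therefore lie in $\mathcal M_T\cap\mathcal M_C$, and

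$$S(1)=\sum_ju_je^{-a_j}\Big/\sum_ju_j .$$

**Two priors.** Let $N=\lceil\delta\log n/3\rceil$ and $s_i=1+i/N$. Define a signed measure $\nu=\nu_1\otimes\nu_2\otimes\nu_3$ on $(u,a,b)$ by

$$\nu_1=2^{-N}\sum_{i=0}^N(-1)^i\binom Ni s_i^{-2}\delta_{s_i},\qquad\nu_2=\delta_1-\delta_2,\qquad\nu_3=e\,\delta_1-e^2\delta_2 .$$

It has total mass zero, and its total variation lies between two positive absolute constants. Normalize its positive and negative parts to probability measures $\Pi_+$ and $\Pi_-$. Under each prior, draw the $d$ triples $(u_j,a_j,b_j)$ independently.

We have $\int u\,d\nu=0$. The identity $\sum_i(-1)^i\binom Ni/(N+i)=N!/\{N(N+1)\cdots(2N)\}$ gives

$$\int ue^{-a}d\nu=2^{-N}\binom{2N}N^{-1}(e^{-1}-e^{-2})(e-e^2).$$

Its absolute value is at least $c\,8^{-N}\ge c\,n^{-0.7\delta}$. Under either prior, $S(1)$ is within $O_p(d^{-1/2})=o_p(n^{-\delta})$ of the ratio $E_\pm(ue^{-a})/E_\pm u$. These two ratios differ by at least $c\,n^{-0.7\delta}$.

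**Indistinguishability.** Put $\ell=2n/d$, and observe a Poisson number of subjects with mean $\ell\sum_ju_j\ge2n$. With probability tending to one, this experiment contains a sample of size $n$. Its cells are independent. Cell $j$ has a Poisson$(\ell u_j)$ number of observations from the conditional law $P_{a_j,b_j}$ of $(Y,R)$.

On $\{Y<1/2\}$, the law $P_{a,b}$ depends only on $b$. On the complement, it is $e^{-b}$ times a law depending only on $a$. Since $\int d\nu_2=0$ and $\int e^{-b}d\nu_3=0$, we have $\iint P_{a,b}\,d\nu_2\,d\nu_3=0$. Cells with zero or one observation thus contribute nothing to the difference between the two mixtures.

Write $\mathrm{Po}_k(s)=e^{-s}s^k/k!$. For $k\ge2$,

$$u^{-2}\mathrm{Po}_k(\ell u)=\frac{\ell^2}{k(k-1)}\mathrm{Po}_{k-2}(\ell u).$$

Since $d\,\mathrm{Po}_k/ds=\mathrm{Po}_{k-1}-\mathrm{Po}_k$, we also have $\sum_k|\partial_u^N\mathrm{Po}_k(\ell u)|\le(2\ell)^N$. An $N$th difference with step $1/N$ is the integral of the $N$th derivative over a cube of volume $N^{-N}$. Therefore

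$$\sum_{k\ge2}\Big|\int\mathrm{Po}_k(\ell u)\,d\nu_1(u)\Big|\le\ell^2(\ell/N)^N .$$

The choice of $c_1$ gives $\ell/N\le6/(c_1\delta)=e^{-6/\delta}$, so $(\ell/N)^N\le n^{-2}$. Summing over the cells, the total variation distance between the two mixtures is $O(d\ell^2n^{-2})=O(\log n/n)$.

Suppose that, along a subsequence, some estimator had error below $n^{-\delta}$ with probability at least $1/2+\varepsilon$ uniformly, for a fixed $\varepsilon>0$. Comparing it with the midpoint of the two ratios would test the mixtures with total error at most $1-2\varepsilon+o(1)$. This contradicts the total variation bound. ∎
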